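\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Ergodic components of surface diffeomorphisms]{Infinitely many ergodic components and large stochastic seas for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct on every compact connected surface a $C^\infty$ area-preserving diffeomorphism with nonzero Lyapunov exponents almost everywhere and infinitely many ergodic components. Such examples were known in dimension three and higher. We also show that arbitrarily $C^\infty$-close to the identity there are area-preserving diffeomorphisms for which one Bernoulli component with nonzero exponents covers all but an arbitrarily small part of the surface. In both cases we realize linked twist maps exactly as return maps of a slowed-down Hamiltonian flow.
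\end{abstract}

\maketitle

\section{Introduction}

A smooth volume-preserving diffeomorphism is called hyperbolic if its Lyapunov exponents are nonzero almost everywhere. By Pesin's spectral decomposition theorem \cite{Pes77}, such a map has at most countably many ergodic components. Katok \cite{Kat79} constructed a hyperbolic Bernoulli diffeomorphism on every surface. Dolgopyat, Hu and Pesin \cite{DHP01} showed that infinitely many components can occur on $\T^3$, and examples close to the identity were later found in dimension four \cite{HT06} and higher \cite{CHY23}. These examples stack the components along a center direction, for which a surface has no room. Two-dimensional examples exist among maps with singularities, such as billiards \cite{Woj86}. To our knowledge, it has remained open whether a smooth hyperbolic surface diffeomorphism can have infinitely many ergodic components.

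The obstacle is regularity. Rescaled copies of Katok's map on shrinking discs do not fit together into a smooth map, and it is hard to produce any hyperbolicity of positive area by a $C^\infty$-small perturbation. Herman \cite{Her98} conjectured that the identity of the disc can be perturbed to have positive metric entropy, and Berger and Turaev \cite{BT19} proved this. Their stochastic island lies in the orbit of a small disc, and they obtain no lower bound on its area. Berger, Gourmelon and Helfter \cite{BGH22} removed this defect for maps that are not required to preserve a given area form, and asked about the area-preserving case. This leaves a second problem: how large can the stochastic sea of an area-preserving map near the identity be?

In this paper we answer both questions with one construction. We slow down a Hamiltonian flow along a thin tube of trajectories. The time needed to cross the tube can then be prescribed at a negligible cost in any $C^r$ norm, and prescribing it produces a twist in the return map. Two tubes and a small kick between them produce a linked twist map.

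Throughout, $M$ is a compact connected surface with a smooth positive area measure of total mass one. It may have boundary and need not be orientable.

\begin{theorem}\label{thm:infinite}
There is a $C^\infty$ area-preserving diffeomorphism of $M$ that has nonzero Lyapunov exponents almost everywhere and infinitely many ergodic components. Up to a null set, each component is an open annulus on which the map is Bernoulli.
\end{theorem}

Thus the countable alternative in Pesin's theorem occurs in the lowest possible dimension.

\begin{theorem}\label{thm:large}
Let $\epsilon>0$. Every $C^\infty$ neighborhood of the identity contains an area-preserving diffeomorphism $f$ of $M$, equal to the identity near $\partial M$, with an invariant open annulus of area greater than $1-\epsilon$ on which $f$ is Bernoulli and has nonzero Lyapunov exponents almost everywhere.
\end{theorem}

Theorem \ref{thm:large} strengthens Herman's conjecture from positive area to almost full area, and its proof is independent of \cite{BT19}. It has the following consequences.

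\begin{corollary}\label{cor}
\begin{enumerate}
\item Every rigid rotation of the disc is a $C^\infty$ limit of area-preserving diffeomorphisms having an ergodic component with nonzero exponents whose area tends to that of the disc.
\item Let $s_i>0$ and $\sum_i s_i<1$. Arbitrarily $C^\infty$-close to the identity of $M$ there is an area-preserving diffeomorphism with disjoint Bernoulli components $\Lambda_i$, all with nonzero exponents, such that $\Lambda_i$ has area greater than $s_i$.
\end{enumerate}
\end{corollary}

Several ingredients have a long history. Slowing down a flow to gain smoothness, and the use of the sphere with four cone points, go back to \cite{Kat79}. The hyperbolicity of linked twist maps is due to Burton and Easton \cite{BE80} and Wojtkowski \cite{Woj80}. Composing return maps by placing boxes one after another is close to the plugins of \cite{BGH22}. We compare the methods in \S\ref{sec:compare}.

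The paper is organized as follows. In \S2 we recall the cone criterion for the Bernoulli property. In \S3 we build a linked twist map that is hyperbolic on a whole annulus. In \S4 we slow down a flow with prescribed crossing times. In \S5 we combine the two, and in \S6 we deduce Theorems \ref{thm:infinite} and \ref{thm:large} and Corollary \ref{cor}.

\section{Main technique}

\subsection{Conventions}
Let $\T=\R/\Z$ and $\cC=\T\times\R$, with coordinates $(t,h)$ and area form $\omega=dh\wedge dt$. The Hamiltonian vector field $X_E$ of a function $E$ is defined by $\omega(\cdot,X_E)=dE$, that is, $\dot t=\partial_hE$ and $\dot h=-\partial_tE$. We use the same convention for coordinates $(x,y)$. For a function $a$ of $h$ we write
$$S_a(t,h)=(t+a(h),h).$$
Adding an integer to $a$ does not change $S_a$.

\subsection{Cones and the Bernoulli property}
By a \emph{cone form} on an open subset of a surface we mean a continuous field $q$ of quadratic forms which is positive on one continuous line field and negative on another. We put $Q=\operatorname{sgn}(q)|q|^{1/2}$. We use the following case of Theorems 2.1 and 4.1 of Katok and Burns \cite{KB94}, which extend the cone method of \cite{Woj85}.

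\begin{theorem}\label{thm:KB}
Let $f$ be a $C^\infty$ area-preserving diffeomorphism of a compact surface, and let $q$ be a cone form on an open set $V$. Suppose that:
\begin{enumerate}
\item $Q(Df^nv)\geq Q(v)$ whenever $n\geq0$, $v$ is based at $p$, and $p,f^np\in V$;
\item there is $\epsilon>0$ such that for almost every $p\in V$ there are $k,l>0$ with $f^kp,f^{-l}p\in V$ and, for all $v$ based at $p$,
$$Q(Df^kv)\geq Q(v)+\epsilon\|v\|,\qquad Q(Df^{-l}v)\leq Q(v)-\epsilon\|v\|.$$
\end{enumerate}
Then $f$ has nonzero exponents almost everywhere on $V_f=\bigcup_{n\in\Z}f^nV$. If $V_f$ is connected, then $f|V_f$ is Bernoulli.
\end{theorem}

\subsection{Reduction to an annulus}

\begin{lemma}\label{lem:embed}
Let $\Omega$ be an open annulus with an area form of finite total mass. There is a diffeomorphism from $\Omega$ onto an open set of full area in the interior of $M$ which multiplies area by a constant.
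\end{lemma}

\begin{proof}
Triangulate $M$ smoothly. The open triangles, together with the open edges crossed by a maximal tree in the dual graph, form an open disc of full area. Remove a point to get an annulus. By the theorem of Greene and Shiohama \cite{GS79}, two area forms of the same finite mass on an open annulus differ by a diffeomorphism.
\end{proof}

\section{The linked twist map and its properties}

Fix $\kappa\in(0,1/20]$, and let $K_0$ be the time-one map of the Hamiltonian $\frac{\kappa}{2\pi}h\sin2\pi t$. Integrating the equations of motion gives
\begin{equation}\label{eq:J}
J:=h\circ K_0=h\,(\cosh\kappa-\sinh\kappa\cos2\pi t).
\end{equation}
In particular $e^{-\kappa}\leq J/h\leq e^\kappa$. Also, $K_0$ commutes with $(t,h)\mapsto(t,ch)$ for every $c\neq0$. Put $\cB=\T\times(\frac23,\frac43)$.

The following proposition says that two opposite twists, along the circles $h=1$ and $J=1$, can be made hyperbolic on all of $\cB$ by an arbitrarily small perturbation.

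\begin{proposition}\label{prop:model}
There are $\delta\in(0,1/20]$, a smooth nondecreasing function $\alpha:\R\to[0,1]$ equal to $0$ on $(-\infty,1-\delta]$ and to $1$ on $[1+\delta,\infty)$, functions $E_n,E_n'\in C_c^\infty(\cB)$, and numbers $\bar\epsilon_n>0$, $n\geq1$, with the following property.

Let $N_1,N_2$ be integers with $N_1N_2<0$, and let $0<\epsilon_n\leq\bar\epsilon_n$. Then $N_1\sum\epsilon_nE_n$ and $N_2\sum\epsilon_nE'_n$ converge in $C^\infty(\cC)$. Let $w,w'$ be their time-one maps, and put
$$A=S_{N_1\alpha}\circ w,\qquad B=K_0^{-1}\circ S_{N_2\alpha}\circ K_0\circ w',\qquad G=B\circ A.$$
Then $G$ is the identity outside $\cB$. Moreover, there are a $G$-invariant set $U\subset\cB$ whose complement in $\cB$ has two points, a cone form $q$ on $U$, and a finite set $\Theta$ such that:
\begin{enumerate}
\item $q(DGv)\geq q(v)$ for all $v\in TU$;
\item for every compact subset of $U\setminus\Theta$ there is $k\geq1$ such that $q(DG^{-k}v)<q(v)<q(DG^kv)$ for all nonzero $v$ based in that subset.
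\end{enumerate}
\end{proposition}

The proof takes up the rest of this section.

\subsection{Two foliations}
Let $P$ be obtained from $\T^2$, with coordinates $(\xi,\eta)$, by removing the four fixed points of $-\mathrm{Id}$ and dividing by $\pm\mathrm{Id}$. The functions $|\xi|=\dist(\xi,\Z)$ and $|\eta|=\dist(\eta,\Z)$ are well defined on $P$. So are the forms $d\xi\wedge d\eta$ and $d\xi\,d\eta$, and the line fields $d\xi=\pm d\eta$.

\begin{lemma}
There is a set $U$, obtained by removing two points from $\cB$, and a diffeomorphism between $U$ and $P$ under which $h-1=|\xi|-\frac14$ near the circle $\{h=1\}$, and $J-1=|\eta|-\frac14$ near the circle $\{J=1\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:J}, the two circles cross transversally at exactly two points. The signs of $h-1$ and $J-1$ divide the rest of $\cB$ into two discs and two annuli adjacent to $\partial\cB$. Remove one point from each disc to obtain $U$. The circles $|\xi|=\frac14$ and $|\eta|=\frac14$ also cross at two points, and they divide $P$ into four punctured discs, again distinguished by signs.

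Pair up the crossing points. Near them, the two required equations define the diffeomorphism. Extend it along each of the four arcs that join the crossing points, using as coordinates the function that vanishes on the arc and a parameter along the arc. This gives a diffeomorphism between smoothly bounded neighborhoods of the two graphs. Each remaining region is a copy of $S^1\times[0,\infty)$, over which the map extends.
\end{proof}

We identify $U$ with $P$. Choose $\delta\leq1/20$ so small that the two equations identify $\{|h-1|\leq\delta\}$ with $\{||\xi|-\frac14|\leq\delta\}$, and likewise for $J$ and $|\eta|$. Put
$$U_1=\{0<|\xi|<\tfrac12\},\qquad U_2=\{0<|\eta|<\tfrac12\},\qquad \Sigma_i=U\setminus U_i.$$
We use coordinates $(\xi,\eta)\in(0,\frac12)\times\T$ on $U_1$, and $(\xi,\eta)\in\T\times(0,\frac12)$ on $U_2$. Note that $\Sigma_1\cap\Sigma_2=\emptyset$. Each circle $\xi=\mathrm{const}$ of $U_1$ meets $\Sigma_2$ in two points, and symmetrically.

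Write $\omega=\rho\,d\xi\wedge d\eta$, where $\rho$ has constant sign. Define action variables $I_1(\xi)$ on $U_1$ and $I_2(\eta)$ on $U_2$ by $I_1'=\int_\T|\rho|\,d\eta$ and $I_2'=\int_\T|\rho|\,d\xi$. Their Hamiltonian vector fields
\begin{equation}\label{eq:X}
X_1=\frac{I_1'}{\rho}\,\partial_\eta,\qquad X_2=-\frac{I_2'}{\rho}\,\partial_\xi
\end{equation}
have flows of period one. On $\{|h-1|\leq\delta\}$ we have $X_1=\partial_t$. On $\{|J-1|\leq\delta\}$ we have $X_2=X_J=K_0^*\partial_t$.

Write the time-$s$ map of $X_1$ as $(\xi,\eta)\mapsto(\xi,Y(\xi,\eta,s))$. The function $\partial_\xi Y$ is $1$-periodic in $s$ and vanishes at $s=0$, while $\partial_sY$ is $1$-periodic and never zero. Hence there is a continuous function $C>0$ on $(0,\frac12)$ with
\begin{equation}\label{eq:C}
|\partial_\xi Y|\leq\tfrac12\,C(\xi)\dist(s,\Z)\,|\partial_sY|.
\end{equation}
We take $C$ large enough for the analogous inequality to hold for $X_2$.

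\subsection{Choice of the twists}
Call a smooth nondecreasing function $a:(0,\frac12)\to[0,1]$ \emph{steep} if
$$a'\geq Ca\ \text{ on }(0,\tfrac14],\qquad a'\geq C(1-a)\ \text{ on }[\tfrac14,\tfrac12).$$
Steep functions form a convex set. For a steep $a$ and any integer $N$,
\begin{equation}\label{eq:steep}
C\dist(Na,\Z)\leq|N|\,a'.
\end{equation}

For $0<d<\frac14$ and $|\xi-\frac14|<d$, set
$$b^d(\xi)=\Big(1+\exp\big(-D\tan\tfrac{\pi(\xi-1/4)}{2d}\big)\Big)^{-1},$$
and extend $b^d$ smoothly by $0$ on the left and by $1$ on the right. We have $b^d(\frac14)=\frac12$ and $(b^d)'\geq Db^d(1-b^d)$. So if $D=D(d)$ is large, $b^d$ is steep, with strict inequalities for $|\xi-\frac14|<d$.

Put $a_0=b^\delta$, and let $\alpha(h)=a_0(h-\frac34)$, extended by $0$ and $1$. Put $b_n=b^{d_n}$, where $d_n\uparrow\frac14$. Fix a nonzero smooth function $e\geq0$ with compact support in $(\frac14-\delta,\frac14+\delta)$. There is $s_0>0$ such that $a_0-se$ is steep for $|s|\leq s_0$. Define
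$$E_n=\int_0^{\xi}(b_n-a_0-c_ne)\,dI_1,\qquad E_n'=\int_0^{\eta}(b_n-a_0-c'_ne)\,dI_2,$$
where $c_n,c_n'$ are chosen so that the integrals over $(0,\frac12)$ vanish. Then $E_n\in C_c^\infty(U_1)$ and $E_n'\in C_c^\infty(U_2)$.

Choose $\bar\epsilon_n$ so that $\sum\bar\epsilon_n\leq\frac12$ and $\sum\bar\epsilon_n(|c_n|+|c_n'|)\leq s_0/2$, and so that the $C^n$ norms of $\bar\epsilon_nE_n$, $\bar\epsilon_nE_n'$ and $\bar\epsilon_nb_n$ are at most $2^{-n}$. Given $0<\epsilon_n\leq\bar\epsilon_n$, put $\epsilon=\sum\epsilon_n$ and
$$a=a_0+\sum_n\epsilon_n(b_n-a_0-c_ne)=(1-\epsilon)(a_0-se)+\sum_n\epsilon_nb_n,$$
where $s=(1-\epsilon)^{-1}\sum\epsilon_nc_n$. Since $|s|\leq s_0$, the function $a$ is steep. Also $a'>0$ on all of $(0,\frac12)$. Define $\tilde a$ in the same way from the $c'_n$.

On $U_1$, the maps $S_{N_1\alpha}$ and $w$ move points along $X_1$ for times $N_1a_0(\xi)$ and $N_1(a-a_0)(\xi)$ respectively. So $A$ moves them for time $N_1a(\xi)$. At points outside $U_1$, the map $S_{N_1\alpha}$ is locally the identity, and $\sum\epsilon_nE_n$ vanishes to infinite order. So $A$ fixes these points and $DA=\mathrm{Id}$ there. In the same way, $B$ moves points of $U_2$ along $X_2$ for time $N_2\tilde a(\eta)$, and fixes all other points with $DB=\mathrm{Id}$. In particular $U$ is invariant.

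\subsection{Monotonicity}
Let $\sigma=\operatorname{sgn}N_1$ and $q=\sigma\rho\,d\xi\,d\eta$. This is a cone form on $U$. On $U_1$ we have $A(\xi,\eta)=(\xi,\hat\eta)$ with $\hat\eta=Y(\xi,\eta,N_1a(\xi))$. Preservation of area gives $(\rho\circ A)\,\partial_\eta\hat\eta=\rho$. Therefore
$$q(DAv)=q(v)+\sigma\,(\rho\circ A)\,\partial_\xi\hat\eta\;v_\xi^2,\qquad \partial_\xi\hat\eta=\partial_\xi Y+N_1a'\,\partial_sY.$$
By \eqref{eq:C} and \eqref{eq:steep}, $|\partial_\xi Y|\leq\frac12|N_1|a'|\partial_sY|$. By \eqref{eq:X}, $\partial_sY$ has the sign of $\rho$. So the coefficient of $v_\xi^2$ is positive on $U_1$. The same computation applies to $B$, where the minus sign in \eqref{eq:X} compensates for $\operatorname{sgn}N_2=-\sigma$. It shows that on $U_2$ the difference $q(DBv)-q(v)$ is a positive multiple of $v_\eta^2$. This proves (1).

Let $\Theta$ consist of the points of $U_1\cap\Sigma_2$ where $2N_1a\in\Z$, and the points of $U_2\cap\Sigma_1$ where $2N_2\tilde a\in\Z$. It is finite because $a$ and $\tilde a$ are bounded and strictly increasing.

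Suppose that $q$ is constant along the forward orbit of a vector $v\neq0$ based at $p\in U$, under alternate applications of $A$ and $B$. Call an application of $A$ active if it takes place in $U_1$, and an application of $B$ active if it takes place in $U_2$. An active application of $A$ requires $v_\xi=0$ and preserves this condition. An active application of $B$ does the same for $v_\eta=0$. Inactive applications change neither the point nor the vector. Hence only one of the two maps is ever active, and one of them is, since $\Sigma_1\cap\Sigma_2=\emptyset$.

Say that it is $A$. Then $A^np\in\Sigma_2$ for all $n\geq1$. These points lie on one circle of $U_1$, which meets $\Sigma_2$ twice, and on which $A$ is conjugate to the rotation by $N_1a$. Thus $A^2$ is the identity on this circle, and $p\in\Theta$. The case of $B$ and the case of backward orbits are the same. So over $U\setminus\Theta$, the form $q$ increases strictly at some time along both halves of the orbit of every nonzero vector. Property (2) follows from (1) and compactness. This completes the proof of Proposition \ref{prop:model}.

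\section{Slowing down the flow}

Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ outside $(3,7)$, $\chi=0$ on $[4,6]$, and
\begin{equation}\label{eq:chi}
\operatorname{Leb}\{0<\chi<z\}\leq\frac{\mathrm{const}}{\log(1/z)}\qquad(0<z<1).
\end{equation}
The usual cutoff functions built from $e^{-1/x}$ have this property. The function
$$H_0(x,y)=y\big(\chi(x)+(1-\chi(x))e^{-1/|y|}\big)$$
is smooth, and it is odd and strictly increasing in $y$. Let $y=Y_0(x,h)$ be its level curve at height $h$. For $h\neq0$, the Hamiltonian flow on this curve satisfies $\dot x=1/\partial_hY_0$. So it goes from $x=0$ to $x=10$ in time
$$T_0(h)=\int_0^{10}\partial_hY_0(x,h)\,dx.$$

For $0<|h|\leq1/e$ we use the variable $L=\log(1/|h|)\geq1$, so that $\partial_L=-h\partial_h$. We call a function $F$ of $h$ \emph{tame} if there are constants $B_j$ with $|\partial_L^jF|\leq B_jL^{B_j}$ on this range for all $j\geq0$.

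\begin{lemma}\label{lem:T0}
The function $hT_0$ is tame, and $|h|\,T_0(h)\leq\mathrm{const}\cdot L^{-2}$ for $0<|h|\leq1/e$. For $x\in[4,6]$, the function $Y_0$ is tame, independent of $x$, and satisfies $|\partial_LY_0|\geq1/(2L^2)$.
\end{lemma}

\begin{proof}
By symmetry assume $h>0$. Fix $x$ and put
$$s=\frac1{Y_0},\qquad \mu=\frac{(1-\chi)e^{-s}}{\chi+(1-\chi)e^{-s}},\qquad u=\frac{s\mu}{1+s\mu}\in[0,1).$$
From $hs=\chi+(1-\chi)e^{-s}\geq e^{-s}$ we get $s+\log s\geq L$. Hence $s\geq1$ and $s\geq L/2$. Differentiating gives $\partial_sL=1/s+\mu$ and $\partial_s\mu=-\mu(1-\mu)$, and therefore
$$\partial_LY_0=-(1-u)Y_0,\qquad \partial_Ls=s(1-u),\qquad \partial_Lu=u(1-u)(1-s+su).$$
By induction, $\partial_L^jY_0=Y_0\big((-1)^j+uR_j(u,s)\big)$ for a polynomial $R_j$ that does not depend on $x$.

If $s\leq2L$, then $us^i\leq(2L)^i$. If $s>2L$, then $u\leq s\mu\leq e^{-s}/h\leq e^{-s/2}$, so $us^i$ is bounded. Thus $Y_0$ is tame uniformly in $x$, and $hT_0=-\int\partial_LY_0\,dx$ is tame.

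Where $\chi=0$ we have $\mu=1$ and $L/2\leq s\leq L$. So $|\partial_LY_0|=1/(s(1+s))$ lies between $1/(2L^2)$ and $4/L^2$. Everywhere $|\partial_LY_0|\leq Y_0\leq2/L$, and by \eqref{eq:chi} the set $\{0<\chi<\sqrt h\}$ has length $O(1/L)$. Where $\chi\geq\sqrt h$ we have $Y_0\leq h/\chi\leq\sqrt h$. Adding the three contributions gives $hT_0=O(L^{-2})$.
\end{proof}

\begin{definition}
A smooth function $T$ on $\R\setminus\{0\}$ is an \emph{admissible time} if $T\geq T_0$, $T=T_0$ for $|h|\geq1/10$, the function $T-T_0$ is integrable, and $hT$ is tame.
\end{definition}

Fix a smooth function $\beta\geq0$ with compact support in $(4,6)$ and integral one. For an admissible time $T$, put
\begin{equation}\label{eq:Y}
Z(h)=\int_0^h(T-T_0),\qquad Y_T(x,h)=Y_0(x,h)+\beta(x)Z(h).
\end{equation}
For each $x$, the function $Y_T(x,\cdot)$ is an increasing homeomorphism of $\R$. Let $H_T(x,\cdot)$ be its inverse.

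\begin{proposition}\label{prop:slow}
The function $H_T$ is $C^\infty$ on $\R^2$ and equals $y$ for $x\notin(3,7)$. On the level $H_T=h\neq0$, its flow goes from $x=0$ to $x=10$ in time $T(h)$. On any compact set, the $C^r$ norm of $H_T$ is bounded in terms of $\int(T-T_0)$ and the constants $B_0,\dots,B_r$ of $hT$.
\end{proposition}

\begin{proof}
The crossing time is $\int_0^{10}\partial_hY_T\,dx=T_0+Z'=T$. Outside the support of $\beta$ we have $H_T=H_0$. Where $|H_T|\geq1/10$ we have $H_T(x,y)=H_0(x,y-\beta(x)Z(\pm1))$.

It remains to consider $4<x<6$ and $0<|h|\leq1/e$. There, by Lemma \ref{lem:T0}, every partial derivative of $Y_T$ in the variables $(x,L)$ is bounded by a constant times a power of $L$. Since $Z'\geq0$, we also have $|\partial_LY_T|\geq1/(2L^2)$. By implicit differentiation, every partial derivative of $L$ as a function of $(x,y)$ is bounded by a constant times a power of $L$. So every partial derivative of $H_T=\pm e^{-L}$ is $O(L^Be^{-L})$ for some $B$. This gives the asserted bound. As $y\to0$ we have $L\to\infty$ uniformly in $x$, so all the derivatives tend to zero. Hence $H_T$ is smooth across $y=0$.
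\end{proof}

\section{Construction of the diffeomorphism}

\subsection{Boxes}
Fix an integer $m\geq1$. Let $\tau(x,y)=(x+1/m,y)$, and define $\pi:\R^2\to\cC$ by $\pi(x,y)=(mx\bmod1,y)$. We use two kinds of area-preserving diffeomorphisms $F$ of $\R^2$. Both preserve the axis $y=0$, equal $\tau$ outside $\{2\leq x\leq7\}$, and carry each point off the axis from $x=-\infty$ to $x=+\infty$. Such a map has a \emph{transit map} $R$ on $\cC\setminus\{h=0\}$, defined by $\pi(F^np)=R(\pi p)$ for $p\in\{x\leq2\}$ and large $n$.

A \emph{slow box} is the time-$1/m$ map of $H_T$, for an admissible time $T$. It delays the level $h$ by the time $T(h)-10$, so its transit map is $S_{-mT}$.

A \emph{kick box} is built from a function $E\in C_c^\infty(\cC)$ with $E(t,0)=0$ and $|\partial_hE|\leq1$. Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $0$ for $x\leq4$ and to $1$ for $x\geq5$. Let $\Psi$ be the time-one map of $\frac1m\vartheta(x)E(mx,y)$, and put $F=\Psi\tau\Psi^{-1}$. The map $\Psi$ is the identity for $x\leq4$. For $x\geq6$ it is a lift of the time-one map of $E$, and such a lift commutes with $\tau$. So $F=\tau$ outside $\{3\leq x\leq7\}$. Since $F^n=\Psi\tau^n\Psi^{-1}$, the transit map is the time-one map of $E$. For fixed $m$, the map $\tau^{-1}F$ depends continuously on $E$ in the $C^\infty$ topology, and it is the identity for $E=0$.

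\subsection{The return map}
Let $\zeta_0\in C_c^\infty(\R)$ equal $1$ near $0$ and satisfy $|(h\zeta_0)'|\leq10$. By rescaling, its support can be taken as small as we wish. Put $E_\kappa=\frac\kappa{2\pi}\zeta_0(h)h\sin2\pi t$, and let $K$ be its time-one map. Then $K=K_0$ near $h=0$.

Take admissible times $T_1,T_2$, and functions $E,E'$ that define kick boxes and have time-one maps $w,w'$. Divide the annulus $\A=(\R/60\Z)\times\R$ into six strips of width $10$. Place in them, from left to right, the boxes given by
$$E,\quad T_1,\quad E',\quad E_\kappa,\quad T_2,\quad -E_\kappa.$$
They fit together to form a $C^\infty$ area-preserving diffeomorphism $f$ of $\A$. We can write
\begin{equation}\label{eq:f}
f=\varphi_H^{1/m}\circ g.
\end{equation}
Here $\varphi_H$ is the flow of the function $H$ that equals the translates of $H_{T_1},H_{T_2}$ in the slow boxes and equals $y$ elsewhere. The map $g$ equals $\tau^{-1}F$ in each kick box and the identity elsewhere.

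Every orbit off the axis goes around $\A$ repeatedly. One circuit, read through $\pi$ on $\{0\leq x<2\}$, induces the map
\begin{equation}\label{eq:G}
\mathcal G=K^{-1}\circ S_{-mT_2}\circ K\circ w'\circ S_{-mT_1}\circ w.
\end{equation}
The \emph{tower} over a $\mathcal G$-invariant set $W\subset\cC\setminus\{h=0\}$ is the union of the orbits that meet $\pi^{-1}W\cap\{0\leq x<2\}$. The tower over an invariant circle $h=\mathrm{const}$ is a simple closed curve going once around $\A$. The tower over the region between two such circles on the same side of $h=0$ is the open annulus between the two curves.

\subsection{Bernoulli components}
For $c\neq0$, let $c\cB$ be the image of $\cB$ under $(t,h)\mapsto(t,ch)$. For a function $F$ on $\cC$, put $F^c(t,h)=cF(t,h/c)$. The scaling conjugates the flow of $F$ to the flow of $F^c$.

\begin{definition}\label{def:adapted}
The map $f$ is \emph{adapted to} $c\neq0$ if there are integers $N_1,N_2$ with $N_1N_2<0$, and numbers $0<\epsilon_n\leq\bar\epsilon_n$, such that:
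\begin{enumerate}
\item $K=K_0$ on $\{|h|\leq2|c|\}$;
\item for $j=1,2$, the function $mT_j(h)+N_j\alpha(h/c)$ is a constant integer on the range $\frac23e^{-\kappa}\leq h/c\leq\frac43e^\kappa$;
\item on $c\cB$ we have $E=N_1\sum\epsilon_nE_n^c$ and $E'=N_2\sum\epsilon_n(E'_n)^c$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:tower}
If $f$ is adapted to $c$, then the tower $\Lambda_c$ over $c\cB$ is an invariant open annulus. On it, $f$ is Bernoulli and has nonzero exponents almost everywhere.
\end{proposition}

\begin{proof}
By \eqref{eq:G}, the scaling conjugates $\mathcal G$ on the closure of $c\cB$ to the map $G$ of Proposition \ref{prop:model}. We transfer $U$, $\Theta$ and $q$ to $c\cB$. The boundary circles are fixed, so $\Lambda_c$ is a relatively compact open annulus. After cutting off $H$ far from $\Lambda_c$, we may regard $f$ as a diffeomorphism of a compact surface.

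Remove from $c\cB$ thin closed collars of its boundary, and small closed discs around $\Theta$ and the two points outside $U$. Call the result $V_0$. The set $V=\pi^{-1}V_0\cap\{0<x<2\}$ is open and connected. It meets $fV=\tau V$, so $V_f$ is connected. Give $V$ the cone form $\pi^*q$.

If $p,f^np\in V$ with $n\geq0$, then $\pi f^n=\mathcal G^k\pi$ near $p$, where $k\geq0$ is the number of circuits. So Proposition \ref{prop:model}(1) gives hypothesis (1) of Theorem \ref{thm:KB}. By Proposition \ref{prop:model}(2) and the compactness of $\overline{V_0}$, there are $k$ and $\epsilon>0$ such that, over $V_0$,
$$Q(D\mathcal G^kv)\geq Q(v)+\epsilon\|v\|,\qquad Q(D\mathcal G^{-k}v)\leq Q(v)-\epsilon\|v\|.$$
By monotonicity these inequalities persist for all larger $k$. Poincar\'e recurrence now gives hypothesis (2).

Thus $f|V_f$ is Bernoulli with nonzero exponents. As the collars and discs shrink, the sets $V_f$ increase to a subset of full area of $\Lambda_c$. Each of them is ergodic, so each already has full area in $\Lambda_c$.
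\end{proof}

\section{Main theorems}

\subsection{Verification of Theorem \ref{thm:infinite}}
Take $m=1$ and $\kappa=1/20$, and fix $\zeta_0$. We make $f$ adapted to $c=\pm2^{-k}$ for all $k\geq k_0$, where $k_0$ is large enough for Definition \ref{def:adapted}(1) to hold. Put $h_0=\frac432^{-k_0}$. Up to a null set, the annuli $c\cB$ tile $\{|h|<h_0\}$.

\emph{The crossing times.} Both times must tend to infinity as $h\to0$, yet they must jump in opposite directions in every annulus. We let them grow in turns. Put $\nu_k=\lceil2^kk^{-3/2}\rceil$ and, for $j=1,2$,
$$n^j_k=\begin{cases}\nu_k&\text{if }k+j\text{ is odd},\\ \nu_{k-1}-1&\text{if }k+j\text{ is even}.\end{cases}$$
Then $N_j(k):=n_k^j-n_{k-1}^j$ equals $-1$ if $k+j$ is even. If $k+j$ is odd, it equals $\nu_k-\nu_{k-2}+1$, which is positive for large $k$. So $N_1(k)N_2(k)<0$. For $k\geq k_0$ define
$$T_j(h)=n_k^j-N_j(k)\,\alpha(2^k|h|)\qquad\text{for }\tfrac35\leq2^k|h|\leq\tfrac32.$$
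Consecutive formulas agree on their overlap, where both equal $n_k^j$. Definition \ref{def:adapted}(2) holds because $\frac35<\frac23e^{-\kappa}$ and $\frac43e^\kappa<\frac32$.

The function $|h|T_j$ is comparable to $L^{-3/2}$, and each of its derivatives in $L$ is bounded. So $T_j$ is integrable near $0$ and $hT_j$ is tame. By Lemma \ref{lem:T0}, $T_j>T_0$ on this range if $k_0$ is large. Hence $T_j$ extends to an even admissible time.

\emph{The kicks.} Put
$$E=\sum_{c,n}N_1(k)\,\epsilon_{c,n}E_n^c,\qquad E'=\sum_{c,n}N_2(k)\,\epsilon_{c,n}(E'_n)^c,$$
where $c=\pm2^{-k}$, $k\geq k_0$, $n\geq1$, and $0<\epsilon_{c,n}\leq\bar\epsilon_n$. Every term has compact support in $\{0<|h|<h_0\}$. Enumerate the pairs $(c,n)$ and choose the coefficients one at a time. If they decrease fast enough, both series converge in $C^\infty$, and the sums and all partial sums define kick boxes. Let $f$ be the resulting map, and let $f_i$ be the map obtained from the first $i$ terms. Then $f_i\to f$ on compact sets, and $f$ is adapted to every $c$.

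The towers over the circles $h=\pm h_0$ are closed curves that are the same for $f$ and all the $f_i$. They bound a relatively compact invariant open annulus $\Omega$. Up to a null set, $\Omega$ is the disjoint union of the annuli $\Lambda_c$. By Proposition \ref{prop:tower}, these are the ergodic components of $f|\Omega$, and each is Bernoulli with nonzero exponents.

\emph{Passing to $M$.} Along orbits of $f_i$ near $\partial\Omega$, the boxes given by the partial sums act as $\tau$. The two crossing times are the constant integers $n^1_{k_0-1}$ and $n^2_{k_0-1}$, so the kicks $K$ and $K^{-1}$ cancel. These orbits therefore close up after exactly
$$\ell=n^1_{k_0-1}+n^2_{k_0-1}+40$$
steps. Thus $f_i^\ell$ is the identity outside a compact subset of $\Omega$. This subset can be chosen independently of the $i$-th coefficient.

Let $\Phi:\Omega\to M$ be given by Lemma \ref{lem:embed}. Extended by the identity, $F_i=\Phi f_i^\ell\Phi^{-1}$ is a $C^\infty$ area-preserving diffeomorphism of $M$. It tends to $F_{i-1}$ as the $i$-th coefficient tends to zero. So in choosing the coefficients we may also require that $F_i$ converge in $\operatorname{Diff}^\infty(M)$. The limit preserves area and equals $\Phi f^\ell\Phi^{-1}$ on $\Phi(\Omega)$, which has full area. A positive power of a Bernoulli map with nonzero exponents has the same two properties. Hence the ergodic components of the limit are the annuli $\Phi(\Lambda_c)$, and Theorem \ref{thm:infinite} is proved.

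\subsection{Verification of Theorem \ref{thm:large}}
This time we use a single annulus $c\cB$, and make it so slow that its tower takes up almost all the area. Fix $r$ such that the given neighborhood contains a $C^r$ neighborhood of the identity.

\emph{The domain.} Choose $\lambda\in(0,1/100)$ with $\frac43/(\frac43+128\lambda)>1-\epsilon$. Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $[\frac23-\lambda,\frac43+\lambda]$, and supported in $[\frac23-2\lambda,\frac43+2\lambda]$. Put $Z_*=\int\psi\leq\frac23+4\lambda$. Let $\hat\beta$ be the sum of the translates of $\beta$ to the two slow boxes. The annulus
$$\Omega=\{-\lambda<y<\lambda+Z_*\hat\beta(x)\}\subset\A$$
has area $120\lambda+2Z_*\leq\frac43+128\lambda$. Fix $\zeta\in C_c^\infty(\Omega)$ equal to $1$ on $\{-\frac\lambda2\leq y\leq\frac\lambda2+Z_*\hat\beta(x)\}$. Take $\zeta_0$ supported in $(-\frac\lambda2,\frac\lambda2)$, and fix $\Phi:\Omega\to M$ as in Lemma \ref{lem:embed}. None of these objects will change.

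\emph{The crossing times.} Given $m$, $\kappa\leq\lambda/2$ and a small $c>0$, put $N=\lceil m/c\rceil$ and
$$T_j(h)=\big(1-\psi(h/c)\big)T_0(h)+\psi(h/c)\,\frac{N-(-1)^j\alpha(h/c)}{m},\qquad j=1,2.$$
Definition \ref{def:adapted}(2) holds with $N_j=(-1)^j$. For small $c$, part (1) holds as well, and Lemma \ref{lem:T0} gives $T_j\geq T_0$. Moreover,
\begin{equation}\label{eq:Zbound}
\int(T_j-T_0)\leq\frac{c(N+1)}{m}Z_*\leq(1+2c)Z_*.
\end{equation}
With $z=h/c$ we have
$$hT_j=(1-\psi(z))\,hT_0+\frac{cN}{m}\,z\psi(z)-(-1)^j\frac cm\,z\psi(z)\alpha(z).$$
The first two terms are tame with constants independent of $m$, $\kappa$ and $c$. The last term depends on $\kappa$ through $\alpha$, but its derivatives in $L$ up to order $r+2$ are at most $1$ once $c$ is small in terms of $\kappa$. So the $T_j$ are admissible. By Proposition \ref{prop:slow}, there is a constant $C_r$, independent of $m$ and $\kappa$, such that
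$$\|\zeta H\|_{C^{r+2}}\leq C_r\qquad\text{for all sufficiently small }c.$$

\emph{The perturbation.} Put $E=-\sum\epsilon_nE_n^c$ and $E'=\sum\epsilon_n(E_n')^c$, and modify \eqref{eq:f} to
$$\tilde f=\varphi_{\zeta H}^{1/m}\circ g.$$
This map is supported in a fixed compact subset of $\Omega$. We choose the parameters in the following order.
\begin{enumerate}
\item Take $m$ so large that the bound $C_r$ makes $\varphi_{\zeta H}^{1/m}$ as $C^r$-close to the identity as required.
\item Take $\kappa$ so small that the kick boxes of $\pm E_\kappa$ are as $C^r$-close to $\tau$ as required.
\item Take $c$ small enough for the estimates above and below.
\item Take the $\epsilon_n$ so small that the kick boxes of $E$ and $E'$ are as $C^r$-close to $\tau$ as required.
\end{enumerate}
Then $\Phi\tilde f\Phi^{-1}$, extended by the identity, lies in the given neighborhood.

The map $f$ in \eqref{eq:f} is adapted to $c$, and $0<H\leq\mathrm{const}\cdot c$ on $\Lambda_c$. By \eqref{eq:Y} and \eqref{eq:Zbound}, for small $c$ we have $\zeta=1$ near this range of levels. So $\tilde f=f$ near $\Lambda_c$, and Proposition \ref{prop:tower} applies to $\tilde f$.

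It remains to estimate the area. The part of $\Lambda_c$ in $\{0\leq x<1/m\}$ has area $2c/(3m)$. Each of its points spends at least $N-2$ iterates in each slow box before it returns. By Kac's formula,
$$\operatorname{area}(\Lambda_c)\geq\frac{2c}{3m}(2N-4)\geq\frac43-\frac{8c}3.$$
For small $c$ this exceeds $(1-\epsilon)\operatorname{area}(\Omega)$. Theorem \ref{thm:large} is proved.

\subsection{Verification of Corollary \ref{cor}}
For (1), it suffices to treat a rotation $R$ of finite order $k$, since these are dense among rotations. Choose a smooth closed disc $D$ that fills almost all of an open sector of angle $2\pi/k$. Apply Theorem \ref{thm:large} to $D$, obtaining a map $g$ and a component $\Lambda$, and extend $g$ by the identity. Then $Rg$ is close to $R$, and its first return map to $D$ is $g$. So $\bigcup_iR^i\Lambda$ is an ergodic component of $Rg$ with nonzero exponents and almost full area.

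For (2), Lemma \ref{lem:embed} provides disjoint compact annuli $D_i$ in the interior of $M$ with areas greater than $s_i$. Apply Theorem \ref{thm:large} to each $D_i$. Take the resulting maps so close to the identity that their composition converges in $C^\infty$ and stays in the given neighborhood.

\subsection{Comparison with earlier approaches}\label{sec:compare}
Berger and Turaev approximate a model map by renormalized iterates near a homoclinic tangency. They then restore the heteroclinic links that the approximation has broken. Here there is nothing to restore. The twists are realized exactly by Proposition \ref{prop:slow}, and the remaining correction in Proposition \ref{prop:model} can be made arbitrarily small after everything else has been fixed. This is what allows us to treat infinitely many adjacent annuli at once.

Positive metric entropy has recently been obtained for the standard map at large parameters \cite{OAI26,Sli26}. Those results concern a fixed family far from the identity, and we do not use them. Our constructions rely on flat functions and give no real-analytic examples. We also make no claim about the dynamics outside the large component in Theorem \ref{thm:large}.

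\end{document}
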